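\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Frac}{Frac}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\m}{\mathfrak m}\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}\newcommand{\fr}{\mathfrak r}
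\newcommand{\rb}{\overline\rho}\newcommand{\Lb}{\overline L}\newcommand{\Vb}{\overline V}

\title{Residual irreducibility and unobstructedness for RACSDC automorphic representations at all but finitely many places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ be a RACSDC automorphic representation of $\GL_n$ over a CM field. We show that, for all but finitely many places $\lambda$, its residual Galois representation is absolutely irreducible and the only obstructions to deforming it are the local ones at the residue characteristic. If the Hodge--Tate weights are non-consecutive, the universal deformation ring is therefore unobstructed for all but finitely many $\lambda$. Guiraud obtained unobstructedness for a set of places of density one, assuming residual irreducibility.
\end{abstract}

\section{Introduction}
Let $F$ be an imaginary CM field with totally real subfield $F^+$, and let $\pi$ be a regular algebraic conjugate self-dual cuspidal (RACSDC) automorphic representation of $\GL_n(\mathbb A_F)$. A place $\lambda\mid\ell$ of its coefficient field gives a representation $\rho_\lambda$ of $G_F$, with semisimple reduction $\rb_\lambda$ over a finite field $k$. Fix a finite set $S$ of places of $F^+$ outside which $\pi$ and $F|F^+$ are unramified, and let $S_\ell$ be its union with the places above $\ell$ and $\infty$. If $\rb_\lambda$ is absolutely irreducible, it extends to $\overline r_\lambda:G_{F^+,S_\ell}\to\mathcal G_n(k)$, where $\mathcal G_n$ is the group of \cite[\S2.1]{CHT}. The deformations of $\overline r_\lambda$ with fixed multiplier $\chi$ then have a universal ring $R^\chi_{S_\ell}(\overline r_\lambda)$. It is called \emph{unobstructed} if
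\[H^2(G_{F^+,S_\ell},\ad\overline r_\lambda)=0,\qquad \ad\overline r_\lambda=\mathfrak{gl}_n(k).\]

Unobstructedness in compatible systems has been studied in these cases:
\begin{itemize}
\item for elliptic curves by Mazur \cite{Maz}, for newforms by Weston \cite{Wes}, who reached all but finitely many $\lambda$ in weight at least $3$, and for Hilbert modular forms by Gamzon \cite{Gam};
\item for $\operatorname{GSp}_4$, under additional hypotheses, in \cite{BMSW};
\item for arbitrary $n$ by Guiraud \cite{Gui}. He assumes that the Hodge--Tate weights are non-consecutive and that $\rb_\lambda$ is absolutely irreducible for a set of $\lambda$ of density one, and proves unobstructedness on a set of density one.
\end{itemize}
Guiraud's irreducibility assumption is known for extremely regular weights \cite{BLGGT}, under divisibility conditions on $n$ \cite{FW}, and in type $G_2$ \cite{Dai}. For arbitrary $\pi$, Patrikis and Taylor \cite{PT} proved irreducibility on a set of positive density. Results for all but finitely many $\lambda$ concern small $n$ \cite{Hui} or assume a supercuspidal component; in the latter case \cite{LTXZZ} also proves an $R=T$-theorem for all but finitely many $\lambda$. Our main result needs none of these hypotheses.

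\begin{Thm}\label{main}
Let $\pi$ be any RACSDC automorphic representation of $\GL_n(\mathbb A_F)$. For all but finitely many $\lambda$ the following hold.
\begin{enumerate}
\item The restriction of $\rb_\lambda$ to $G_{F(\zeta_\ell)}$ is absolutely irreducible.
\item Restriction is an isomorphism
$H^2(G_{F^+,S_\ell},\ad\overline r_\lambda)\cong\bigoplus_{u\mid\ell}H^2(F^+_u,\ad\overline r_\lambda)$.
\item If at each embedding of $F$ no two Hodge--Tate weights differ by $1$, then $R^\chi_{S_\ell}(\overline r_\lambda)$ is unobstructed. It is a power series ring in $[F^+:\Q]\,n(n+1)/2$ variables.
\end{enumerate}
\end{Thm}

By base change and twisting, part 1 extends to all regular algebraic polarizable cuspidal representations over CM or totally real fields. The exceptional set is not effective. For consecutive weights the local terms in part 2 need not vanish. For instance, they are non-zero for a CM elliptic curve over $\Q$ at primes with $a_\ell=\pm1$ which split completely in $F$. We do not prove that such primes have density zero for general $\pi$.

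The main work is part 1. For large $\ell$, the representation $\pi$ has no congruences at its own level. Adding Taylor--Wiles places therefore produces a family over a power series ring. Differentiating this family gives enough Galois cohomology classes to bound the codimension of its reducible locus. Reducible divisors are excluded by Poincar\'e duality on a Shimura variety. We obtain a self-dual lattice with small Selmer groups, and a count of Hodge--Tate weights shows that its reduction is irreducible.

Several ingredients are borrowed. Patching with ultrafilters is due to Scholze \cite{Sch}, and patched Selmer groups appear in \cite{Swe}. Newton and Thorne \cite{NT} use Taylor--Wiles families of pseudo-characters to study Selmer groups without residual hypotheses. The preservation of monodromy in Proposition \ref{TW} is an integral form of an argument of Taylor--Yoshida \cite{TY} and Caraiani \cite{Car}. Section \ref{raise} starts from Ribet's level raising calculation \cite{Rib} and proves a form of Mazur's principle by means of congruent tame characters, as used in \cite{Tay}. Lemma \ref{image} adapts ideas of Serre, Wintenberger and Hui on residual images.

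Section \ref{data} fixes the auxiliary fields, characters and places. Section \ref{forms} collects the automorphic input, and Section \ref{frame} sets up the cohomological framework. The family is studied in Section \ref{family} and its twists in Section \ref{raise}. Theorem \ref{main} is proved in Section \ref{final}.

\section{Notation}
We usually drop $\lambda$ from the notation and choose an embedding $\overline\Q\to\overline\Q_\ell$ above it. An object is \emph{fixed} if it does not depend on $\lambda$. We always assume that $\ell$ is large compared with the fixed data. In particular, finitely many fixed algebraic numbers, or systems of Hecke eigenvalues, remain distinct modulo $\lambda$. The coefficient ring $\cO\ni\zeta_\ell$ is the ring of integers of a sufficiently large finite extension of $\Q_\ell$, with uniformizer $\varpi$ and residue field $k$.

Frobenius elements are geometric. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$ and reduction $\omega$. We write $H_\tau$ for the set of weights of $\rho$ at $\tau$, and $d=[F^+:\Q]$. For a representation $A$ of $G_F$ put $A^*=A^{c,\vee}(1-n)$, and call $A$ \emph{polarized} if $A\cong A^*$. A polarized representation with distinct polarized constituents is semisimple, since every irreducible subrepresentation is also a quotient. A matrix is \emph{regular} if its eigenvalues are distinct.

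\paragraph{Fontaine--Laffaille modules}
A finite Galois module is \emph{FL} if, above $\ell$, it is a subquotient of a crystalline representation with weights in a fixed interval. This property passes to subquotients, duals and tensor products. Such a module $M$ has multisets of weights $H_\tau(M)$ and local groups $H^1_f$, which classify FL extensions. The functor $H^1_f$ is right exact, and $h^1_f-h^0$ is the number of negative weights \cite[\S2.4.1]{CHT}.

\paragraph{Purity}
Let $u$ be a fixed place. After a finite extension, inertia at $u$ acts unipotently on $\rho$, and the Frobenius eigenvalues are fixed Weil numbers of weights $n-1+i$, $i\in\Z$ \cite{Car}. They define a grading $\bigoplus\operatorname{gr}_i$ on every reduction or deformation of $\rho$. The logarithm $\mathsf N$ of a tame generator has degree $-2$. We call the representation \emph{pure at $u$} if all maps $\mathsf N^i:\operatorname{gr}_i\to\operatorname{gr}_{-i}$ are bijective, and use the same word for tensor constructions. Over a field, purity says that all Jordan strings of $\mathsf N$ are centred at $0$. Centres add in tensor products. Hence if $A$ is pure, then $H^2(F_u,\End A)=0$, and $H^2(F_u,A\otimes\theta^{-1})=0$ for each fixed algebraic character $\theta$ of weight $n-1$.

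\paragraph{Cayley--Hamilton algebras}
We use determinants and generalized matrix algebras as in \cite[Ch.~1]{BC} and \cite{Che}. Our Cayley--Hamilton algebras $\cE$ contain a residually regular element. Its eigenprojectors $e_a$ make $\cE$ a generalized matrix algebra in which each $e_a\cE e_a$ consists of scalars. \emph{Ribet's lemma} will mean the following statement \cite[\S1.5]{BC}. Suppose that such an $\cE$ is finite over a Noetherian local domain $R$ and spans a full matrix algebra over $\Frac R$. Then the graph of non-split extensions between the simple $\cE/\m_R\cE$-modules is connected. If there are two simple modules, there are non-split extensions in both directions.

\section{Auxiliary fields, characters and places}\label{data}
Fix a non-principal ultrafilter on the set of places $\lambda$. Until Section \ref{final}, assertions are made for $\lambda$ in a set belonging to this ultrafilter, and fixed objects may depend on the ultrafilter.

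Let $\rho^+$ be the sum of $\rho$ and finitely many fixed polarized algebraic characters, with distinct infinity types and with weights outside the sets $H_\tau$. By Sen's theorem, a maximal torus of its algebraic monodromy group has distinct weights (cf.\ \cite[Lemma 5.3.1]{BLGGT}). By Chebotarev's theorem there is thus a fixed prime $p_0$, split completely in $F$, such that at no place above $p_0$ is a quotient of two Frobenius eigenvalues of $\rho^+$ a root of unity. The next lemma is proved in Appendix A.

\begin{Lem}\label{image}
There are a fixed finite Galois extension $E|F^+$ containing $F$ and a fixed integer $e\geq1$ with the following properties.
\begin{enumerate}
\item[(a)] The constituents of $\rb^+|G_E$, called \emph{blocks}, are distinct and stay irreducible over each fixed extension. Every subgroup of $\rb^+(G_E)$ of index at most $n!$ spans the same algebra $\cD$ as $\rb^+(G_E)$. Characters of order at most $n$ occurring in $\ad\rb^+$ are trivial on $G_E$.
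\item[(b)] If $A$ is a constituent of $\rb^+$ over a fixed field $E'$, the sum of all its weights at all embeddings is $(n-1)[E':\Q]\dim A/2$.
\item[(c)] Every $e$-th power in $\F_\ell^\times$ is $\omega(z)$ for some $z\in G_E$ with $\rb^+(z)$ scalar. The regular elements of $\rb^+(G_{E(\zeta_\ell)})$ span $\cD$.
\item[(d)] Let $G$ be an extension of the image of $G_F$ or $G_E$ under $\rb^+\oplus\omega$ by a finite $\ell$-group whose $G$-chief factors are subquotients of $\ad\rb^+$. If the constituents of a $G$-module $W$ occur in $\ad\rb^+$, then $H^0(G,W(1))=H^1(G,W(1))=0$.
\end{enumerate}
\end{Lem}

We also use Guralnick's theorem \cite{Gur} in this form: if a finite group has a faithful semisimple module of bounded dimension in large characteristic, then all its modules of bounded dimension are semisimple and have trivial $H^1$.

\paragraph{The base field}
Patrikis and Taylor prove that $\rho_\lambda$ is irreducible for some $\lambda$. They also prove that every CM extension of $F$ lies in a CM field, Galois over $\Q$, over which $(\rho_\lambda)$ is a sum of systems attached to polarizable cuspidal representations \cite[Theorems 1.7 and 2.1]{PT}. Call $\pi$ \emph{primitive} if such a sum always has one term. Until Section \ref{final} we assume that $\pi$ is primitive and $n\geq2$. We write $\pi$ also for its base changes.

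The group $G_{F^+}$ permutes the blocks of $\rb$, with elements outside $G_F$ acting by conjugate duality. Let $\Xi$ be its image in the permutation group. Let $v_0$ be a place above a prime $p_0$ chosen for $\rho$. Potential automorphy and the usual solvable base changes give a CM field $F_0\supset F$, Galois over $\Q$, with $F_0^+\ne\Q$, such that:
\begin{itemize}
\item $\pi$ has Iwahori-fixed vectors everywhere, and the primes below its ramification split in an imaginary quadratic field $\cK\subset F_0$;
\item all places of $F_0^+$ above rational primes ramified in $F_0$ split in $F_0$;
\item $F_0$ contains the eigenvalues of $\rho(\Frob_{v_0})$, which are Weil numbers, and the maximal totally real subfield of the extension cut out by $\Xi$.
\end{itemize}
Over $F_0^+$ the group $\Xi$ is generated by complex conjugations. It does not change under further totally real extensions.

Choose a cyclic field $K_1$ of large prime degree in which the primes below the ramification of $\pi$ are inert. Choose a real quadratic field $K_2$ in which these primes and $\ell$ split; one of the three quadratic subfields of a suitable biquadratic field will do. We take both fields ramified only at new primes which split in $F_0$. From now on $F=F_0K_1K_2$, and $\sigma$ generates $\operatorname{Gal}(F|F_0K_1)$. The number $\nu$ of places of $F^+$ at which $\pi$ ramifies is independent of $K_1$. We may therefore assume
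\begin{equation}\label{big}
[F:F_0]>n^2\nu+2n^2+2n+3.
\end{equation}

\paragraph{The characters}
Let $\Phi$ be the set of embeddings of $F$ extending a given embedding of $\cK$. For each $\tau\in\Phi$ and each integer $a\notin H_\tau$ between $\min H_\tau$ and $\max H_\tau$, choose a polarized algebraic character $\theta$ as follows. Its weight at $\tau$ and $\tau\sigma$ is $a$. Its weights at the other elements of $\Phi$ exceed all weights of $\rho$. One of these, at $\tau_1$ say, is very large compared with all the others. Finally, $\theta$ is ramified only above primes split in $\cK$, and not above $v_0$. We use different very large weights for different pairs $(\tau,a)$.

Let $\Theta$ be the resulting finite set, and apply Lemma \ref{image} to $\rho^+=\rho\oplus\bigoplus_{\theta\in\Theta}\theta$. Fix also an algebraic character $\mu$ with $\mu\mu^c=\epsilon$, ramified only above primes split in $\cK$. Let $T\neq\emptyset$ be a fixed finite set of places of $F^+$ above such primes, outside which $\pi$, $\mu$ and all $\theta$ are unramified.

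\paragraph{Linking places}
A \emph{$\theta$-linking place} is a place $v$ of $F$ of degree one, outside $T_\ell$, such that $q_v\equiv1\bmod\ell$ and $\rb(\Frob_v)$ is regular with $\overline\theta(\Frob_v)$ as an eigenvalue.

\begin{Lem}\label{link}
Let $\theta\in\Theta$, let $\Lb$ be a representation of $G_{F,T_\ell}$ over $k$ with semisimplification $\rb$, and put $\Vb=\Lb\otimes\theta^{-1}$. Every non-zero class in $H^1(G_{F,T_\ell},\Vb^\vee(1))$ has non-zero restriction to some $\theta$-linking place.
\end{Lem}
\begin{proof}
Let $u\mid\ell$ be the place induced by $\tau_1$, of residue degree $f$. Let $C=\F_{\ell^f}^\times$ if $u$ is split over $F^+$, and let $C$ be the subgroup of order $\ell^{f/2}+1$ otherwise. On inertia at $u$, the character $\overline\theta^\sigma/\overline\theta$ is $x\mapsto x^{m(\ell)}$, where the coefficients of the polynomial $m$ are, up to sign, its weights at the embeddings inducing $u$. As $\ell$ splits in $K_2$, neither $\tau_1\sigma$ nor $\tau_1\sigma c$ induces $u$. In the split case one coefficient of $m$ therefore dominates the sum of the others. In the inert case $m=(1-X^{f/2})m'$, where $m'$ has this property. Such a polynomial is prime to $X^f-1$. Taking resultants shows that the image of inertia has bounded index in $C$.

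Lift $\sigma$ to an element $\tilde\sigma$ of an inertia group at a prime ramified in $K_2$. Then $\rb(\tilde\sigma)=1$ and $\omega(\tilde\sigma)=1$. Using commutators with $\tilde\sigma$, we see that $\overline\theta(\ker(\rb\oplus\omega))$ contains a subgroup of bounded index in $C$.

Let $g$ be a sufficiently divisible fixed power of a Frobenius element above $v_0$. The eigenvalues of $(\rho\otimes\theta^{-1})(g)$ are distinct elements $x\in F$ with $xx^c=1$, and their reductions lie in this subgroup. By Lemma \ref{image}(c) we may multiply $g$ by an element with scalar image so that $\omega(g)=1$. We obtain $g_1,\dots,g_n\in G_{F(\zeta_\ell)}$ with the same regular image under $\rb$, such that the $\overline\theta(g_a)$ are its eigenvalues.

By Lemma \ref{image}(d), the given cocycle is non-zero on $G'=\ker(\Lb\oplus\overline\theta\oplus\omega)$. Its values there span a non-zero submodule, on which some $g_a$ has the eigenvalue $1$. Hence its value at some $hg_a$, $h\in G'$, is non-zero in $\Vb^\vee/(g_a-1)$. Now apply Chebotarev's theorem.
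\end{proof}

For given $\lambda$ there are finitely many $\theta$, $\Lb$ and classes. Choose a finite set $P$ of linking places which serves for all of them.

\paragraph{Taylor--Wiles places}
A \emph{Taylor--Wiles place of depth $N$} is a place $w$ of $F$ of degree one which splits completely in $E(\zeta_{\ell^N})$ and for which $\rb^+(\Frob_w)$ is regular. We order the eigenvalues of $\rb(\Frob_w)$. Choose one such place $w_0$ of depth $1$, and put $T'=T_\ell\cup P\cup\{w_0\}$, identifying places with the places of $F^+$ below them. Let $\overline\cE$ be the largest Cayley--Hamilton quotient of $k[[G_{E,T'}]]$ for $\det\rb^+$. It is a finite algebra, and its radical consists of the entries between different blocks.

\begin{Lem}\label{primes}
There are sets $Q_N$ of Taylor--Wiles places of depth $N$, of cardinality $r\ge2$ independent of $N$, such that no non-zero class in $H^1(G_{E,T'},\overline\cE^\vee(1))$ is trivial at all places above $Q_N$. Their residue characteristics can be taken distinct and prime to $T'$.
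\end{Lem}
\begin{proof}
Let $G$ be the image of $G_{E(\zeta_\ell)}$ in $\overline\cE^\times$ and $U$ the kernel of $G\to\cD^\times$. The chief factors in $U$ occur in modules $\Hom(A,B)$ for different blocks $A,B$. By Lemma \ref{image}(c) and Guralnick's theorem, $G$ has no quotient of order $\ell$. So $G$ is also the image of $G_{E(\zeta_{\ell^N})}$.

Let $J$ be the span of the elements of $G$ with regular image in $\cD$. It surjects onto $\cD$ and satisfies $JU=J$. Let $I_U$ be the augmentation ideal of $k[U]$. Then $\overline\cE/\overline\cE I_U=\cD$, as the blocks have no non-split extensions over $\rb^+(G_E)$. Thus $\overline\cE=J+\overline\cE I_U$. Since $I_U$ is nilpotent, $J=\overline\cE$.

Let $x$ be a cocycle with non-zero class. By Lemma \ref{image}(d), $x(h)\ne0$ for some $h\in G_{E(\zeta_{\ell^N})}$ with trivial image in $G$. Choose a regular $g\in G_{E(\zeta_{\ell^N})}$ with $x(h)(g)\neq0$. One of $x(g)(g)$ and $x(hg)(hg)$ is non-zero, whereas both vanish for coboundaries. A place with Frobenius $g$ or $hg$ therefore detects $x$. Choose one place for each class, and add further places if necessary.
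\end{proof}

\section{Automorphic forms on unitary groups}\label{forms}
Let $U_m$ be the definite unitary group of the form $\sum_{i=1}^m x_ix_i^c$. Let $U'$ be the unitary group which agrees with $U_n$ except at two infinite places exchanged by $\sigma$, where it has signature $(1,n-1)$. Its Shimura varieties are projective of dimension $2n-2$. Galois representations coming from $U_m$ are twisted by $\mu^{m-n}$, so that they are polarized. The base level $K$ is a fixed small principal congruence subgroup at $T$, of the same depth for all groups, and is hyperspecial elsewhere.

For a level $K'\subset K$ which is hyperspecial at $\ell$ and at the inert places, let $\cM(K')$ be the module of $\cO$-valued algebraic automorphic forms on $U_m$, or the middle \'etale cohomology for $U'$. We take it in the weight of $\pi$ and localize at its residual Hecke eigensystem. For $U_{n+1}$ we use $\pi\boxplus\theta$, $\theta\in\Theta$, instead. We need the following known results.

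\begin{enumerate}
\item[(F1)] \textbf{Galois representations and vanishing.} Every constituent of $\cM(K')[1/\ell]$ has an isobaric base change \cite{Lab}. Its Galois representation is crystalline at $\ell$ and compatible with the local Langlands correspondence at split places \cite[Theorem 2.1.1]{BLGGT}, \cite{Car}. Above $p_0$ no two residual Frobenius eigenvalues have quotient $1$ or $p_0$. Hence the base change is a sum of cuspidal representations and is locally generic. For the same reason, the localized cohomology of $U'$ modulo $\varpi$ vanishes outside the middle degree \cite[Theorem 1.1 and the remarks after it]{CS}. Consequently, if $K''$ is normal in $K'$, then $\cM(K'')$ is projective over $\cO[K'/K'']$ with coinvariants $\cM(K')$.

\item[(F2)] \textbf{Multiplicities.} Let $\pi'$ be RACSDC and unramified at the inert places. It occurs exactly once on the definite group \cite[Theorems 5.4 and 5.9]{Lab}. On $U'$ it contributes $\pi'^{K'}\otimes W$, with $W^{\rm ss}=\rho_{\pi'}\otimes\rho_{\pi'}^\sigma$ (Matsushima's formula, \cite{Lab} and \cite[\S9]{SS}). A regular sum $\pi'\boxplus\theta'$, unramified at the inert places, occurs on $U_{n+1}$ with multiplicity $\frac12(1+\prod_{\tau\in\Phi}\varepsilon_\tau)$. The sign $\varepsilon_\tau$ depends only on the position of the weight of $\theta'$ among those of $\pi'$ at $\tau$ (\cite[Theorem 5.1]{Lab}, \cite{CHL}; this is a case of Arthur's formula \cite[Theorem 1.7.1]{KMSW}). For our weights $\varepsilon_\tau=\varepsilon_{\tau\sigma}$, so the multiplicity is one.

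\item[(F3)] \textbf{Duality.} Conjugation of coordinates in an orthogonal basis defines an involution of each group. At split places it can be normalized to $g\mapsto{}^tg^{-1}$. For $U'$ it defines a $c$-semilinear automorphism of the Shimura variety \cite{BG}. Compose Poincar\'e duality with this involution and, at places of Iwahori or pro-$p$ Iwahori level, with the invertible Hecke operator of the longest Weyl element. This gives a perfect symmetric pairing on $\cM(K')$. The spherical operators, diamond operators, Bernstein operators and simple reflections are self-adjoint. For $U'$ the pairing identifies $\cM^c$ with $\cM^\vee(2-2n)$.
\end{enumerate}
The geometric references work with similitude groups. One passes to $U'$ in the usual way, by restricting to a union of components and removing a character twist.

Let $Q$ be a finite set of Taylor--Wiles places. Let $\Delta_w$ be a cyclic $\ell$-power quotient of the multiplicative group of the residue field at $w$, and put $\Delta_Q=\prod_w\Delta_w^{n+1}$. At $w$ use the subgroup of the Iwahori subgroup whose diagonal entries are trivial in $\Delta_w$. Let $\cM_Q$ be the summand on which the Bernstein operators have the ordered residual Frobenius eigenvalues, with $\overline\theta(\Frob_w)$ last. In rank $n$ we use the first $n$ factors and extend scalars to $\cO[\Delta_Q]$.

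As usual \cite{KT}, $\cM_Q$ is free over $\cO[\Delta_Q]$ with coinvariants isomorphic to $\cM(K)$. At $w$ the associated Galois representations are sums of characters $\chi_{w,a}$, given on inertia by the diamond operators. The pairing of (F3) gives a perfect $\cO[\Delta_Q]$-bilinear pairing. Since $\ell$ is large, class field theory gives a unique character $\xi_Q:G_F\to\Delta_Q$, unramified outside $Q\cup Q^c$, with $\xi_Q\xi_Q^c=1$ and equal on inertia at each $w$ to the last diamond operator.

\begin{Prop}\label{TW}
\begin{enumerate}
\item There is an $n$-dimensional determinant $D_Q$ of $G_F$ over $\cO[\Delta_Q]$ whose specialization at any character $\psi$ belongs to a RACSDC representation $\pi_\psi$ occurring in $\cM_Q$. We have $\pi_1=\pi$.
\item For $U_{n+1}$ there is a self-adjoint idempotent $\mathsf e$, built from Hecke operators at $T$, such that $\mathsf e\cM_Q$ is free of rank one. Its Galois determinant is $D_Q\cdot\theta\xi_Q$.
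\item There is a free $\cO[\Delta_Q]$-module $H_Q$ of rank $n^2$ on which $G_F$ acts with the characteristic polynomials of $D_Q\otimes D_Q^\sigma$. It satisfies $H_Q^c\cong H_Q^\vee(2-2n)$ and is pure at $T$.
\end{enumerate}
\end{Prop}
\begin{proof}
Only finitely many eigensystems occur at level $K$, so $\cM(K)$ involves only $\pi$, or only $\pi\boxplus\theta$. The module $\pi^K$ for the Hecke algebra at $T$ remains absolutely irreducible modulo $\lambda$. For $U_n$, the $\psi$-part of $\cM_Q$ therefore consists of a single representation $\pi_\psi$, and $\dim\pi_\psi^K=\dim\pi^K$. The spherical operators act by scalars on every $\psi$-part of a free module, hence through $\cO[\Delta_Q]$. This gives $D_Q$.

Suppose that $\pi_\psi$ has several cuspidal summands. Descend each of them to a smaller definite group. By freeness over the diamond operators, each is congruent to a form of fixed level whose weight lies in a fixed finite set. So $\pi$ is congruent to one of finitely many fixed non-cuspidal isobaric sums. This is impossible for large $\ell$, and part 1 follows.

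For $U'$ and $U_{n+1}$, the representations $\pi_\psi$ and $\pi_\psi\boxplus\theta\psi(\xi_Q)$ exhaust the $\psi$-parts, by (F2) and comparison of dimensions. The invariant form of an irreducible representation of a $p$-adic $\GL_m$, twisted by $g\mapsto{}^tg^{-1}$, is symmetric \cite{RS}. So some fixed self-adjoint Hecke operator $h$ at $T$ acts on $\pi^K$, or on $(\pi\boxplus\theta)^K$, as an idempotent of rank one. Put $\mathsf e=\lim h^{m!}$, and for $U'$ put $H_Q=\mathsf e\cM_Q$.

It remains to prove purity at a place $u$ where $\pi$ ramifies. By Nakayama's lemma we may take $Q=\emptyset$. We may also use Iwahori level at $u$ and $\sigma u$, since the localized cohomology there is a sum of copies of $H_\emptyset$. Caraiani \cite[\S\S3--5]{Car} proves the following. The integral model, like the powers of the universal abelian scheme over it, is locally \'etale over a product of two strictly semistable schemes. The graded pieces of the monodromy filtration of its nearby cycles are sums of shifted and twisted constant sheaves on smooth projective strata. The $\pi$-part of the rational cohomology of each stratum, with our coefficients, lies in the middle degree.

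With coefficients in $\cO$, the nearby cycles are locally a tensor product of two complexes, each with a filtration for which the maps $\mathsf N^i:\operatorname{gr}_i\to\operatorname{gr}_{-i}$ are isomorphisms \cite{Sai}. For large $\ell$ the tensor product filtration has the same property. This property characterizes it, so it glues. Its graded pieces are lattices in the constant sheaves above. The integral cohomology of the finitely many strata is torsion-free for large $\ell$ \cite{Gab}, and the Hecke eigensystems in each degree are independent of $\ell$ \cite{KM}. The localized weight spectral sequence is therefore concentrated in one total degree. It degenerates, which proves purity.
\end{proof}

\section{A framework of patched Selmer groups}\label{frame}
Fix $\lambda$ and a second non-principal ultrafilter, on the set of depths $N$. Index each $Q_N$ by one set $Q$ of size $r$, and take $\Delta_w=\Z/\ell^N$. Then $\cO[\Delta_{Q_N}]$ is a quotient of
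\[\Lambda=\cO[[y_{w,a}:w\in Q,\ 1\le a\le n+1]],\]
with the $1+y_{w,a}$ mapping to generators. Let $\m$ be the maximal ideal. For a prime $\p$ with residue field $\kappa(\p)$, write $M(\p)=M\otimes_\Lambda\kappa(\p)$.

A sequence of $\Lambda$-modules $M_N$ with boundedly many generators is patched by taking the ultraproduct of the $M_N/\m^j$ and then the limit over $j$. Galois actions patch to actions of the ultrapowers $\Gamma\supset\Gamma_F\supset\Gamma_E$ of $G_{F^+}\supset G_F\supset G_E$. This applies to the algebras generated by the Galois representations occurring in automorphic modules of bounded rank. Indeed, the Galois images have boundedly many generators and all elements are integral of bounded degree, so the algebras have boundedly many module generators by Shirshov's theorem.

By a \emph{module} we mean a finite $\Lambda$-module $M$ with $\Gamma$-action such that each $M/\m^j$ is an ultraproduct of finite FL modules with these properties: they are unramified outside $T_\ell\cup\{w_0\}\cup Q_N$, their constituents over $E$ occur in $\ad\rb^+$, and at each Taylor--Wiles place they are sums of eigenspaces for the characters $\chi_{w,a}/\chi_{w,b}$. Let $M_w$ be the part with $a=b$. The other parts have no local cohomology.

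Let $H^i(M)$ be the patched cohomology of the Selmer complexes \cite{Nek} with the condition $H^1_f$ at $\ell$, the full local complex at $T$, and the unramified condition elsewhere. Define $H^i_Q(M)$ by allowing all of the local $H^1$ at $Q_N$. These are $\delta$-functors with values in finite $\Lambda$-modules. They vanish in degree $3$ by duality and Lemma \ref{image}(d). We extend them to localizations of modules, and to $\Gamma_F$-modules by induction. There is an exact sequence
\begin{equation}\label{res}
0\to H^1(M)\to H^1_Q(M)\xrightarrow{\ \rm res\ }\bigoplus_{w\in Q}M_w\to H^2(M)\to H^2_Q(M)\to0 .
\end{equation}
For a vector space $M$ over $\kappa(\p)$ we have
\begin{equation}\label{euler}
h^1(M)-h^0(M)-h^2(M)=\chi(M):=\sum_{\tau:F^+\to\overline\Q_\ell}\#\{h\in H_\tau(M):h<0\}-\sum_{u\mid\infty}\dim M^{c_u}.
\end{equation}
For finite modules this is the Greenberg--Wiles formula, in terms of lengths. The general case follows by taking multiplicities with respect to a system of parameters of $\Lambda/\p$. For a $\Gamma_F$-module, $\chi(M)$ is the number of negative weights at all embeddings of $F$, minus $d\dim M$.

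If $M$ is free over $\Lambda$, then $H^2(M)(\p)=H^2(M(\p))$, and $H^1(M(\p))$ surjects onto $\operatorname{Tor}_1(H^2(M),\kappa(\p))$. Hence
\begin{equation}\label{pres}
H^2(M)_\p\text{ has a presentation with $h^2(M(\p))$ generators and $h^1(M(\p))$ relations.}
\end{equation}

\begin{Def}
An \emph{admissible algebra} is a module $\cE$ which is a quotient of $\Lambda[\Gamma_E]$, is FL under left multiplication, and for which $\cE/\m$ is a quotient of $\overline\cE$. Here $\Gamma_F$ acts by conjugation and $c$ acts by $g\mapsto-\epsilon(g)^{1-n}cg^{-1}c$.
\end{Def}
The condition on $\cE/\m$ will hold because our algebras are Cayley--Hamilton and an inertia generator at $w\in Q$ equals $\sum_a(1+y_{w,a})e_{w,a}$, where the $e_{w,a}$ are the Frobenius eigenprojectors.

\begin{Prop}\label{key}
Let $\cE$ be admissible.
\begin{enumerate}
\item We have $H^2_Q(\cE)=\bigoplus_{u\in T}H^2(F_u^+,\cE)$. For $v\in P$, the map $H^1_Q(\cE)\to H^1_{\rm ur}(F_v,\cE)$ is surjective.
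\item Let $\partial$ be an $\cO$-derivation of $\Lambda$ with a compatible derivation $\tilde\partial$ of $\cE_\p$. Then $g\mapsto\tilde\partial(g)g^{-1}$ gives a class in $H^1_Q(\cE_\p)$ with residues $\sum_a\partial\log(1+y_{w,a})\,e_{w,a}$.
\item The derivations $\partial$ with $\partial\p\subset\p$ span a subspace of $\kappa(\p)^{(n+1)r}$ of codimension at most $\hgt\p$, and at most $\hgt\p-1$ if $\varpi\in\p$.
\end{enumerate}
\end{Prop}
\begin{proof}
1. Replace the local conditions of $H_Q$ at $T'$ by the zero complex. The resulting functor $H^2_{Q,c}$ is right exact, since $H^3_{Q,c}=0$. The dual of $H^2_{Q,c}(\cE/\m)$ consists of the classes in $H^1(G_{F^+,T'},(\cE/\m)^\vee(1))$ which are trivial at $Q_N$. These inject into the group in Lemma \ref{primes}, so they vanish. By Nakayama's lemma $H^2_{Q,c}(\cE)=0$. The long exact sequence comparing $H_{Q,c}$ with $H_Q$ gives both claims.

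2. Clear denominators so that $\tilde\partial$ preserves the image of $\cE$. Through $g\mapsto g+\varepsilon\tilde\partial g$, the algebra $\cE[\varepsilon]/\varepsilon^2$ is a finite $\cE$-module, hence FL. So the cocycle satisfies the condition at $\ell$. Its residues are found by differentiating the formula for inertia, using $e\tilde\partial(e)e=0$ for an idempotent $e$. They correspond under $\Gamma$ at all places of $E$ above $w$. Now corestrict to $\Gamma$ and divide by $[E:F^+]$.

3. These derivations form the kernel of a linear map to the dual of $\p\Lambda_\p/\p^2\Lambda_\p$. All derivations kill $\varpi$.
\end{proof}

\begin{Lem}\label{rigid}
Let $R$ be a local ring of a finite $\Lambda$-algebra. Consider two polarized FL representations of $\Gamma_F$ over $R$, with ramification as above and with the same inertial characters at the Taylor--Wiles places. Suppose that they have the same absolutely irreducible reduction $A$, and that $H^1(\ad A)=0$. Then they have the same trace.
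\end{Lem}
\begin{proof}
If they agree modulo $\m_R^j$, their difference modulo $\m_R^{j+1}$ defines a class in $H^1(\ad A)\otimes\m_R^j/\m_R^{j+1}$. So they are conjugate modulo every power of $\m_R$.
\end{proof}

\section{The Taylor--Wiles family}\label{family}
Take $\Delta_{w_0}=\Z/\ell$ and a character $\psi_0$ of $\Delta_{w_0}^{n+1}$. Specialize Proposition \ref{TW} for $Q_N\cup\{w_0\}$ at $\psi_0$, and patch. We obtain a determinant $D$ and a free module $H$ over $\Lambda$. Modulo $\varpi$ they are independent of $\psi_0$. Let $\varrho$ be the semisimple representation over $\Frac\Lambda$ with determinant $D$. Let $\cA\subset\cB$ be the $\Lambda$-algebras generated by $\varrho(\Gamma_E)$ and $\varrho(\Gamma_F)$. The algebra $\cA$ is admissible.

For a prime $\p$, the semisimple quotient of $\cA_\p$ has the form $\cD_\p=\prod_j\End(L_j)$. The $L_j$ correspond to the parts of a partition of the set of blocks of $\rb$, and $\Xi$ permutes them.

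Suppose that $\Xi$ fixes each $L_j$. Let $\mathbf e_j\in\cA$ be the corresponding sums of eigenprojectors of a regular element. Each $g\in\Gamma_F$ commutes with the $\mathbf e_j$ after multiplication by a unit of $\cA_\p$. Since $\mathbf e_j\cA_\p\mathbf e_j$ is a full matrix algebra, it follows that $\cB_\p=\cA_\p$. So the $L_j$ are polarized representations of $\Gamma_F$. We call $\p$ \emph{good} if $\Xi$ fixes each $L_j$ and the pairing on each $L_j$ is symmetric.

\begin{Lem}\label{good}
Every prime of height at most $n+3$ is good.
\end{Lem}
\begin{proof}
Put $n_j=\dim L_j$. At each embedding, $\cD_\p$ has $\sum n_j(n_j-1)/2$ negative weights. A complex conjugation has $n_j(n_j\mp1)/2$ invariants on a factor that it fixes, according to the sign of the pairing, and $n_j^2$ invariants on a pair of factors that it exchanges. So each infinite place contributes at most $0$ to $\chi(\cD_\p)$.

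If some $L_j$ is moved by $\Xi$, then some complex conjugation moves a factor, and this happens at all places above one place of $F_0^+$. If all are fixed and some pairing is alternating, it is so at every infinite place. Thus $\chi(\cD_\p)\le-[F:F_0]$ unless $\p$ is good.

Derivations preserving $\p$ act on $\cD_\p$ entry by entry. Proposition \ref{key}, \eqref{res} and \eqref{euler} give
\[nr-\hgt\p\le h^1_Q(\cD_\p)=nr+\chi(\cD_\p)+h^0(\cD_\p)+h^2_Q(\cD_\p)\le nr+\chi(\cD_\p)+n+n^2\nu .\]
The lemma now follows from \eqref{big}.
\end{proof}

\begin{Lem}\label{selfdual}
Let $\p$ have height one. Then $\bigoplus L_j$ is pure at $T$. After scaling its pairing, each irreducible summand of $\varrho$ has a stable self-dual $\Lambda_\p$-lattice.
\end{Lem}
\begin{proof}
We first show that the $L_i\otimes L_j^\sigma$ are absolutely irreducible and distinct. Since $r\ge2$, there is $w\in Q$ for which the $y_{w,a}$ are distinct modulo $\p$. Let $\Gamma_w\subset\Gamma_E$ be the normal closure in $\Gamma_F$ of inertia at $w$. It acts trivially on the $L_j^\sigma$, and without multiplicities on $\bigoplus L_i$. If $L_i|\Gamma_w$ were reducible, $\Gamma_E$ would permute its constituents transitively. Then $\tr L_i$ would vanish on a coset of a subgroup of index at most $n!$. Reducing modulo $\m$ contradicts Lemma \ref{image}(a). The claim follows by using $\Gamma_w$ and its $\sigma$-conjugate. The same argument applies at the prime $0$.

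Thus $H(\p)$ is self-dual with distinct self-dual constituents, and so equals $\bigoplus L_i\otimes L_j^\sigma$. It is pure. Hence all Jordan strings of $\bigoplus L_i$ have the same centre. The average degree is $0$, so this centre is $0$.

Let $\varrho'$ be an irreducible summand of $\varrho$, and $L'$ a stable lattice in it contained in its dual $L'^\perp$. For a constituent $L_i$ of its reduction, let $\delta_i\in\Z/2$ be the multiplicity of $L_i$ in $L'^\perp/L'$. It is independent of $L'$, because the $L_i$ are polarized. The corresponding invariant of $\varrho'\otimes\varrho'^\sigma$ at $L_i\otimes L_j^\sigma$ is $\delta_i+\delta_j$. This tensor product is an absolutely irreducible orthogonal summand of $H\otimes\Frac\Lambda$, with its pairing multiplied by a scalar. As $H$ is self-dual, $\delta_i+\delta_j$ is independent of $i$ and $j$.

After scaling the pairing on $\varrho'$, all $\delta_i$ therefore vanish. Choose $L'$ maximal with $L'\subset L'^\perp$. Then $L'^\perp/L'$ is killed by $\p$, so it has no repeated constituent. Hence it is zero.
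\end{proof}

\begin{Prop}\label{divisor}
If $\p$ has height one, then $\cA_\p$ is a product of matrix algebras over $\Lambda_\p$, and all $H^i(\cA_\p)$ vanish.
\end{Prop}
\begin{proof}
Write $\p=(t)$. Let $\cA'\supset\cA_\p$ be the product of the endomorphism rings of the lattices in Lemma \ref{selfdual}. These lattices have semisimple reduction. Hence $\cA'/t$ is the direct sum of the modules
\[W_{ii}=\ad L_i,\qquad W_{ij}=\Hom(L_i,L_j)\oplus\Hom(L_j,L_i),\]
where $\{i,j\}$ runs through the pairs belonging to a common summand of $\varrho$. Both $\cA_\p/t$ and $\cA'/\cA_\p$ are successive extensions of these modules. All of them have $h^0=\chi=0$, because $\p$ is good. Their local $H^2$ at $T$ vanishes by purity.

In an eigenbasis of a regular element, $\cA_\p$ consists of the matrices whose entries lie in prescribed ideals of $\Lambda_\p$. So every derivation preserving $\p$ extends to $\cA_\p$. Proposition \ref{key} and \eqref{res} give
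\begin{equation}\label{one}
\operatorname{length}H^2(\cA_\p)\le1 .
\end{equation}
The modules $H^1(\cA_\p)$ and $H^1(\cA')$ are torsion-free of rank zero, so they vanish. The Euler characteristic of $\cA'/\cA_\p$ is zero. Therefore $H^2(\cA')$ also has length at most one, and $\sum h^1(W_{ij})\le1$.

Suppose that $\cA_\p\neq\cA'$. By Ribet's lemma exactly one summand of $\varrho$ has reducible reduction, and it has exactly two constituents. Entries between these constituents are divisible by $t$, so the product of two such entries lies in $t^2\cA_\p$. The map which is the identity on these entries and zero on the diagonal blocks is therefore a derivation of $\cA_\p/t^2$. Up to inner derivations it is independent of the choice of idempotents, so its class is $c$-invariant. It is not inner modulo $t$: an inner derivation killing the diagonal blocks acts by opposite scalars on the two off-diagonal blocks.

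So $H^1(\cA_\p/t^2)\to H^1(\cA_\p/t)$ is non-zero. This map is multiplication by $t$ from $H^2(\cA_\p)[t^2]$ to $H^2(\cA_\p)[t]$, which contradicts \eqref{one}. Hence $\cA_\p=\cA'$. Now every derivation of $\Lambda$ extends, and \eqref{res} gives $H^2(\cA_\p)=0$.
\end{proof}

\begin{Prop}\label{generic}
For $\psi_0=1$, the representation $\varrho$ is absolutely irreducible.
\end{Prop}
\begin{proof}
Otherwise $D=D_1D_2$ with polarized determinants $D_1,D_2$ of positive dimension. Let $\eta$ be a character of order $\ell$ with $\eta\eta^c=1$, ramified exactly at $w_0$ and $w_0^c$. Let $\psi$ be the inertial type of $(D_1\otimes\eta)D_2$ at $w_0$, and let $D^\psi$ be the family with $\psi_0=\psi$.

Apply Proposition \ref{divisor} at $(\varpi)$ to both families. Over $\Lambda_{(\varpi)}$, both $D^\psi$ and $(D_1\otimes\eta)D_2$ are sums of deformations of the same $L_j$, and $H^1(\ad L_j)=0$. They are equal by Lemma \ref{rigid}. Setting all $y_{w,a}=0$ gives $\rho=\rho_1\oplus\rho_2$ and $\rho_{\pi_\psi}=\rho_1\eta\oplus\rho_2$. Likewise $\rho_{\pi_{\psi'}}=\rho_1\oplus\rho_2\eta$ for some $\psi'$. Hence
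\[\pi_\psi\boxplus\pi_{\psi'}=\pi\boxplus(\pi\otimes\eta).\]
All four terms are cuspidal. By the theorem of Jacquet and Shalika, $\pi_\psi$ is $\pi$ or $\pi\otimes\eta$. Its inertial type at $w_0$ excludes both.
\end{proof}

From now on $\psi_0=1$.

\begin{Thm}\label{lattice}
The representation $\varrho$ has a stable free $\Lambda$-lattice $L$ with a perfect symmetric pairing. It is pure at $T$, and $H^2(\ad L)=0$. If $\hgt\p\le3$, then $L(\p)|\Gamma_E$ is absolutely irreducible and $H^1(\ad L(\p))=0$.
\end{Thm}
\begin{proof}
Let $L$ be the reflexive hull of $\cB e_1=\bigoplus_ae_a\cB e_1$. It is free because $\Lambda$ is factorial. By Propositions \ref{divisor} and \ref{generic}, $\cB_\p=\End L_\p$ in height one. So $L$ is homothetic to its dual in height one, and the pairing can be scaled to be perfect. The determinants of the maps $\mathsf N^i$ lie in no prime of height one, by Lemma \ref{selfdual}. Hence they are units.

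We have $\chi(\ad L(\p))=0$ and $h^0(\ad L(\p))\le n$ for every $\p$. Let $\p$ be a minimal prime of the support of $H^2(\ad L)$. By \eqref{pres} and the height bound for ideals of maximal minors,
\[\hgt\p\le h^0(\ad L(\p))+1\le n+1.\]
So $\p$ is good. Then $h^0=0$ and $\hgt\p\le1$, contrary to Proposition \ref{divisor}. Thus $H^2(\ad L)=0$. At a good prime we get $H^1(\ad L(\p))=0$. There $L(\p)=\bigoplus L_j$, and Ribet's lemma shows that there is only one summand.
\end{proof}

\section{Level raising and twisted Selmer groups}\label{raise}
Put $\Lb=L/\m L$. This representation need not be semisimple a priori.

\begin{Thm}\label{twist}
For every $\theta\in\Theta$ we have $H^1(\Lb\otimes\theta^{-1})=0$.
\end{Thm}

Let $\vartheta$ be obtained by patching the characters $\theta\xi_{Q_N}$. Put $V=L\otimes\vartheta^{-1}$ and $\Vb=V/\m V$. Then $h^0(\Vb)=\chi(\Vb)=0$, so $H^2(V)$ has a square presentation by \eqref{pres}.

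Let $v\in P$ be a $\theta$-linking place, with norm $q$, Frobenius lift $\phi$ and tame generator $\gamma$. Put $\beta=\vartheta(\phi)$, let $\alpha$ be the eigenvalue of $\phi$ on $L$ congruent to $\beta$, and set
\[s=\beta-q\alpha,\qquad s'=\alpha-q\beta .\]
Apply Proposition \ref{key}(1) to the algebra $k$ generated by $\overline\theta$. It shows that $\beta$ modulo $\varpi$ has a non-zero linear term in the variables $y_{w,n+1}$. These do not occur in $\alpha$. Hence $\varpi,s$ are part of a regular system of parameters. Also $s'\equiv(1-q^2)\alpha\bmod s$.

\begin{Lem}\label{codim}
Let $\p\supset(\varpi,s)$ have height at most $3$, and let $0\ne x\in H^1(V(\p))$. Then $\hgt\p=3$, and the restriction of $x$ to $v$ is non-zero.
\end{Lem}
\begin{proof}
Put $\kappa=\kappa(\p)$. By Shapiro's lemma, $x$ defines an off-diagonal polarized deformation of $L(\p)\oplus\vartheta$ over $\kappa[\varepsilon]/\varepsilon^2$. Since $x\neq0$ and $L(\p)|\Gamma_E$ is irreducible, $\Gamma_E$ spans
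\[\cE=(\End L(\p)\times\kappa)\oplus\varepsilon\,(V(\p)\oplus V(\p)^\vee).\]
This is the localization of an admissible algebra. It has $h^0=\chi=0$ and no local $H^2$ at $T$. Hence $h^1_Q(\cE)=(n+1)r$.

An unramified class at $v$ is a first order variation of $\phi$. Impose the linear condition that $\alpha-\beta$ does not vary. If $x$ is trivial at $v$, choose it with $x(\phi)=0$, and impose also that the component in the line $H^1_{\rm ur}(F_v,V(\p))$ vanishes. By Proposition \ref{key}(1), these $b=1$ or $2$ conditions are independent on $H^1_Q(\cE)$.

The non-zero class $\varepsilon x$ satisfies them and has no residues. Derivations preserving $\p$ act on $\cE$ entry by entry. Their classes also satisfy the conditions, since $\alpha=\beta$ in $\kappa$. By Proposition \ref{key}(2,3),
\[(n+1)r-b\ \ge\ 1+(n+1)r-(\hgt\p-1).\]
So $\hgt\p\ge b+2$.
\end{proof}

\begin{Prop}\label{steinberg}
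There are a normal local domain $R\supset\Lambda$, finite over $\Lambda$, and a polarized determinant of $\Gamma_F$ over $R$ lifting $\rb\oplus\overline\theta$, with the following properties. Its Cayley--Hamilton algebra is FL. Away from $T_\ell$, $v$ and $v^c$, it has the same ramification as $L\oplus\vartheta$. Let $\tr$ be its trace, and let $I\subset R$ be generated by the elements $\tr(g)-\tr L(g)-\vartheta(g)$. Then:
\begin{enumerate}
\item[(a)] Inertia at $v$ is unipotent. The element $\phi$ has eigenvalues $X_1,\dots,X_{n+1}\in R$ with $X_1=qX_2$.
\item[(b)] Some prime $\q_0\supset I$ lies over $(s)$.
\item[(c)] Let $\fr$ be a prime containing $\varpi$ but not $I$. If the representation at $\fr$ is absolutely irreducible and unramified at $v$, it is killed by $\prod_{a\ge2}(\phi-X_a)$.
\end{enumerate}
\end{Prop}
\begin{proof}
On $U_{n+1}$ use at $v$ the subgroup of the Iwahori subgroup whose first diagonal entry is trivial in the quotient $\langle\delta\rangle\cong\Z/\ell$. Normalize the Bernstein operators $X_a$ to be the eigenvalues of $\phi$, and $\delta$ to correspond to $\gamma$. Localize so that $X_1,X_2$ have the repeated residual eigenvalue and $X_3,\dots,X_{n+1}$ have the others. Apply $\mathsf e$ and patch over the $Q_N$. We get a finite free $\Lambda[\langle\delta\rangle]$-module $M$. The self-dual module $M_0=M/(\delta-1)$ carries a simple reflection $\mathsf T$. With suitable numbering,
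\[(\mathsf T-q)(\mathsf T+1)=0,\qquad \mathsf TX_1\mathsf T=qX_2.\]
At finite level, a constituent of $M_0$ is generic at $v$. So it is either unramified at $v$, and then described by Proposition \ref{TW}(2), or it has one Steinberg factor of size two, and then $\mathsf T=-1$ and $X_1=qX_2$. Define $I$ in the algebra of operators on $M$ as in the statement. It follows that
\begin{equation}\label{oldnew}
I(X_1-qX_2)M_0=0 .
\end{equation}
It also follows that the part of $M_0$ with $\mathsf T=q$ is free on a vector $m_0$ of unit norm, killed by $I$.

\emph{Raising the level.} Let $m_1$ be the component of $X_1m_0$ orthogonal to $m_0$. The Hecke relations give $m_1=X_1m_0-\frac{\alpha+\beta}{q+1}m_0$ and
\[\frac{\langle m_1,m_1\rangle}{\langle m_0,m_0\rangle}=\frac{q(\alpha+\beta)^2}{(q+1)^2}-\alpha\beta=-\frac{ss'}{(q+1)^2}.\]
This has valuation one at $(s)$. So $m_1$ is non-zero and isotropic over the residue field of $(s)$. Let $M^{\rm new}$ be the orthogonal complement of $m_0$ and $m_1$. It is stable under all operators, and on it $\mathsf T=-1$ and $X_1=qX_2$. Its fibre at $(s)$ contains the image of $m_1$, which is killed by $I$. Hence its support contains a prime over $(s)$ which contains $I$. Let $R$ be the normalization of a component of the support through this prime. As $M^{\rm new}$ is torsion-free, $R\supset\Lambda$. This proves (a) and (b).

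\emph{Lowering the level.} Put $Y=\prod_{a\ge2}(\phi-X_a)$ and
\[Z=\bigl(X_1-(1+\delta+\dots+\delta^{q-1})X_2\bigr)\prod_{a\ge3}(X_1-X_a).\]
For all $g$ we claim the identity
\begin{equation}\label{mazur}
Z\,\tr(g(\gamma-1))=(\delta-1)\tr(gY)\quad\text{on }M.
\end{equation}
It suffices to check it on the constituents at finite level. If $\delta\neq1$, the local representation is a sum of characters of which only the first is ramified, and $1+\dots+\delta^{q-1}=1$. Then $\gamma-1=(\delta-1)e_1$ and $Y=Ze_1$ for the first projector $e_1$. If $\delta=1$, then $\gamma=1$ or $Z=0$. This proves \eqref{mazur}.

For $t\in I$ we have $tZM\subset(\delta-1)M$ by \eqref{oldnew}. Multiply \eqref{mazur} by $t$ and use $(\delta-1)M/(\delta-1)^2M\cong M_0/\ell$. We obtain
\[t\,\tr(gY)M_0\subset\tr(g(\gamma-1))M_0+\ell M_0 .\]
In the situation of (c), choose $t\notin\fr$. Since $\fr$ lies over a prime in the support of $M_0$, we get $\tr(gY)\in\fr$ for all $g$. Irreducibility gives $Y=0$.
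\end{proof}

\begin{proof}[Proof of Theorem \ref{twist}]
Write $H^1_v$ for the Selmer group relaxed at $v$. Ramification at $v$ gives an exact sequence
\[H^1_v(V/s)\xrightarrow{\ \partial_v\ }\Lambda/s\longrightarrow H^2(V)/s .\]
We show that $\partial_v$ is surjective. By Lemma \ref{codim}, $H^2(V)$ vanishes at $(\varpi,s)$, and hence at $(s)$. So $H^2(V)/s$ has projective dimension at most one over the regular ring $\Lambda/s$, and has no associated prime of height greater than one. It therefore suffices to prove surjectivity at each prime $z\ni s$ of $\Lambda$ of height two with $\varpi\notin z$.

Choose a prime $z'\supset(z,\varpi)$ of height three, and primes $\q_0\subset\tilde z\subset\tilde z'$ of $R$ over $(s)\subset z\subset z'$.

\medskip\noindent\textbf{Claim 1.} \emph{At a prime $\q\subset\tilde z'$ with $I\not\subset\q$, the representation is absolutely irreducible.}

Otherwise, over $(R/\q)_{\tilde z'}$ it is a sum of deformations of $L(z')$ and $\vartheta$. Each of the two has residually distinct eigenvalues at $\phi$ and unipotent inertia. As $q\equiv1$, both are unramified at $v$. Theorem \ref{lattice} and Lemma \ref{rigid} identify them with $L$ and $\vartheta$. Thus $I\subset\q$.

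\medskip\noindent\textbf{Claim 2.} \emph{At a prime $\q\subset\tilde z$ of height one with $I\not\subset\q$, the representation is ramified at $v$.}

Suppose not, and choose a prime $\fr\subset\tilde z'$ minimal over $(\q,\varpi)$. It has height two. Every prime containing $I$ contains $ss'$, by (a). If $I\subset\fr$, then $\fr$ therefore lies over $(\varpi,s)$. Ribet's lemma for $(R/\q)_\fr$ gives a non-zero Selmer class of $V$ at $(\varpi,s)$, contrary to Lemma \ref{codim}. If $I\not\subset\fr$, apply Ribet's lemma to $(R/\fr)_{\tilde z'}$, using Claim 1. We obtain a non-zero Selmer class of $V$ at $z'$. By (c), $\phi$ is semisimple on the corresponding extension, so the class is trivial at $v$. This also contradicts Lemma \ref{codim}.

\medskip
Since $ss'\ne0$ in $R$, we have $I\neq0$, and the generic representation is irreducible by Claim 1. Let $\cE$ be the algebra it generates over $R_{\tilde z}$. The $X_a$ are distinct modulo $\tilde z$, so the eigenprojectors $e_a$ of $\phi$ lie in $\cE$. The projector $e_1$ belongs to $\vartheta$, and $(1-e_1)\cE(1-e_1)$ is a full matrix algebra. The element $\gamma-1$ lies in the fractional ideal $B=e_2\cE e_1$.

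We claim that $\gamma-1$ generates $B$ at every prime $\q$ of height one. If $I\not\subset\q$, this follows from Claims 1 and 2. If $I\subset\q$, then $\q$ lies over $(s)$, and $B_\q/\q B_\q$ defines a non-split extension of $\vartheta$ by $L$ at $\q$. At $v^c$, the module $(V/s)_z$ has no Frobenius eigenvalue congruent to $1$ or $q^{-1}$, so it has no local cohomology. The Selmer group at $(s)$ vanishes, so the extension is ramified at $v$. This says that $\gamma-1$ generates $B_\q$.

As $R$ is normal, $B=R_{\tilde z}(\gamma-1)$. So $\cE e_1$ is free. Its reduction modulo $\q_0$ is an extension of $\vartheta$ by $L$ over $R_{\tilde z}/\q_0$ whose ramification at $v$ is a unit. This ring is faithfully flat over the discrete valuation ring $(\Lambda/s)_z$. Hence $\partial_v$ is surjective at $z$, and so it is surjective.

Reducing modulo $\m$ gives a class for $\Vb$ which is ramified at $v$ and satisfies the Selmer conditions elsewhere. By global reciprocity, every dual Selmer class for $\Vb$ is trivial at $v$. This holds for all $\theta$-linking places in $P$. By the choice of $P$ the dual Selmer group is zero. The local $H^2$ at $T$ vanishes by purity. So $H^2(\Vb)=0$, and \eqref{euler} gives $H^1(\Vb)=0$.
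\end{proof}

\section{Irreducibility and unobstructedness for RACSDC representations}\label{final}
\begin{Thm}\label{prim}
If $\pi$ is primitive, then for all but finitely many $\lambda$ the representation $\rb_\lambda$ is absolutely irreducible and pure at every place where $\pi$ ramifies.
\end{Thm}
\begin{proof}
We may assume $n\geq2$. If there were infinitely many exceptions, we could choose the ultrafilter of Section \ref{data} to be supported on them. So it suffices to show that $\Lb$ is irreducible; it is pure by Theorem \ref{lattice}. That theorem and \eqref{euler} also give $h^1(\ad\Lb)=h^0(\ad\Lb)\le n$. Hence
\begin{equation}\label{sub}
\chi(W)\le h^1(W)\le n+n^2\quad\text{for every $G_{F^+}$-submodule }W\subset\ad\Lb .
\end{equation}

Suppose that $\Lb$ has an irreducible subrepresentation $A$, of dimension $m$, which is not polarized. Then $A$ is isotropic and $\Lb/A^\perp\cong A^*$. For $\tau\in\Phi$ and $a\in\Z$ put
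\[f_\tau(a)=\#\{h\in H_\tau(A):h<a\}-\#\{h\in H_\tau(A^*):h<a\}.\]
We have $H_{\tau c}(A)=n-1-H_\tau(A^*)$. Lemma \ref{image}(b) therefore gives
\[\sum_{\tau\in\Phi}\sum_{a\in\Z}f_\tau(a)=0.\]
If $\theta$ is the character attached to $(\tau,a)$, then $\chi(A\otimes\theta^{-1})=f_\tau(a)+f_{\tau\sigma}(a)$. No constituent of $\Vb$ is trivial, so Theorem \ref{twist} gives $H^1(A\otimes\theta^{-1})=0$. Hence this number is at most $0$. Also $f_\tau$ vanishes outside the range of $H_\tau$. So the terms with $a\notin H_\tau$ have sum at most $0$. Counting negative weights, we get
\[\chi\bigl(\Hom(\Lb/A,A)\bigr)=\sum_{\tau\in\Phi}\sum_{a\in H_\tau}f_\tau(a)\ge0 .\]

Let $\mathfrak n\subset\ad\Lb$ be the nilradical of the stabilizer of $A\subset A^\perp$, and let $\mathfrak z=\Hom(\Lb/A^\perp,A)\subset\mathfrak n$. Both are $G_{F^+}$-submodules, and $\mathfrak n/\mathfrak z$ is induced from $\Hom(A^\perp/A,A)$. The pairing is symmetric, so each complex conjugation has $m(m-1)/2$ invariants on $\mathfrak z$. Thus $2\chi(\mathfrak z)=\chi(\mathfrak z|G_F)+dm$, and
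\[\chi(\mathfrak n)+\chi(\mathfrak z)=\chi\bigl(\Hom(\Lb/A,A)\bigr)+dm\ge d .\]
This contradicts \eqref{sub} and \eqref{big}.

So all irreducible subrepresentations of $\Lb$ are polarized. As the constituents are distinct, $\Lb$ is their orthogonal sum. Then $h^0(\ad\Lb)=0$, and hence $H^1(\ad\Lb)=0$. By Proposition \ref{generic} and Ribet's lemma, there is only one summand.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We return to the original $F$ and to arbitrary $\pi$.

\emph{Irreducibility.} Choose a Galois CM extension over which $(\rho_\lambda)$ is a sum of the largest possible number of cuspidal systems. Up to twist, these belong to primitive RACSDC representations. The Galois group permutes them transitively, because some $\rho_\lambda$ is irreducible. By Theorem \ref{prim} their reductions are absolutely irreducible for almost all $\lambda$. They are distinct because their weights are disjoint. Hence $\rb$ is absolutely irreducible. It is also pure at all places above $S$.

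If $\rb$ became reducible over $F(\zeta_\ell)$, then $\ad\rb$ would contain a character of order at most $n$ which is ramified at $\ell$. Lemma \ref{image}(a), applied with arbitrary ultrafilters, excludes this for almost all $\lambda$. This proves part 1.

\emph{Global obstructions.} Purity gives $H^2(F^+_u,\ad\overline r)=0$ for $u\in S$. The Frobenius eigenvalues at a fixed place show that $H^0(G_{F^+},\ad\overline r(1))=0$. By the Poitou--Tate sequence, part 2 now amounts to the vanishing of every class $x\in H^1(G_{F^+,S_\ell},\ad\overline r(1))$ which is locally trivial at $S_\ell$. Such a class is also trivial at any further fixed place, so we may enlarge $S$. We may also make a fixed solvable base change which preserves cuspidality, after which $F|F^+$ is unramified, $S$ is split and (F2) applies to $U_n$. Part 1 holds over the new field, so $\rb(G_{F(\zeta_\ell)})$ is adequate \cite[Appendix]{Tho}.

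Suppose that $x\neq0$. By the proof of \cite[Proposition 4.4]{Tho} (see also \cite[\S7]{Tho2}), there are a split place $w$ with $q_w\equiv1\bmod\ell$ and $\rb(\Frob_w)$ semisimple, and an eigenprojector $e$ of $\rb(\Frob_w)$, such that $\tr(e\,x(\Frob_w))\neq0$. Use at $w$ the level and the projector of \cite[Propositions 5.9 and 5.12]{Tho}, and at $S$ an idempotent $\mathsf e$ as in Proposition \ref{TW}. Since $\pi$ has no congruences at the base level, the resulting module is free of rank one over $\cO[\Z/\ell]$. So the Hecke operators act through this ring. They give a lift of $\overline r$ on which inertia at $w$ acts by the tautological character on the image of $e$, and trivially on its complement. Reduce this lift to $k[\varepsilon]/\varepsilon^2$. We get a class in $H^1(G_{F^+,S_\ell\cup\{w\}},\ad\overline r)$ with residue $e$ at $w$. Its local pairing with $x$ is non-zero at $w$ and zero elsewhere, contrary to global reciprocity. This proves part 2.

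\emph{Local obstructions.} For a place $\tilde u$ of $F$ over $u\mid\ell$, the dual of $H^2(F_u^+,\ad\overline r)$ embeds in $\Hom_{G_{F_{\tilde u}}}(\rb,\rb(1))$. As in \cite{Gui}, the image of a non-zero homomorphism would be an FL module with weights in $H_\tau\cap(H_\tau-1)$. Under the hypothesis of part 3 this set is empty. So $H^2(G_{F^+,S_\ell},\ad\overline r)=0$, and the global Euler characteristic formula gives $h^1=[F^+:\Q]\,n(n+1)/2$.
\end{proof}

\section*{Appendix A: A lemma on residual images}
\begin{proof}[Proof of Lemma \ref{image}]
Let $\mathbf G$ be the Zariski closure of the ultraproduct of the groups $(\rb^+_\lambda\oplus\omega)(G_F)$, over the ultraproduct of the fields $\overline\F_\ell$. This field has characteristic zero, and $\mathbf G$ is reductive because it acts semisimply. The identity component $\mathbf G^\circ$ is defined by finitely many equations. So it cuts out extensions $E_\lambda|F$ of bounded degree.

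These extensions are unramified at $\ell$. Wild inertia has no small quotients. By Fontaine--Laffaille theory, tame inertia is the image of the group of tuples $(x,x^\ell,\dots,x^{\ell^{f-1}})$, $x\in\F_{\ell^f}^\times$, under a homomorphism of tori with bounded $f$ and bounded exponents. In the ultraproduct these tuples are Zariski dense in $\mathbb G_m^f$, so their image has connected closure. By the Hermite--Minkowski theorem, $E_\lambda$ is constant along the ultrafilter. Let $E$ be its Galois closure over $F^+$.

(a) Subgroups of bounded index in the image of $G_E$ have ultraproduct dense in $\mathbf G^\circ$. A Frobenius element of $E$ above $p_0$ is regular, so the blocks are distinct. A character of $\mathbf G$ of finite order is trivial on $\mathbf G^\circ$. This gives all the assertions.

(b) Let $h$ be the sum of the weights. The composite of $\det A$ with the transfer $G_\Q\to G_{E'}^{\rm ab}$ is $\omega^{-h}$ times a character of bounded order. Evaluate a fixed power of it at a fixed unramified prime $p$. We obtain a congruence between numbers from fixed finite sets, hence an equality. Comparing absolute values gives $p^h=p^{(n-1)[E':\Q]\dim A/2}$.

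(c) The image of $G_E$ has no non-trivial normal $\ell$-subgroup. By \cite[Theorem 0.2]{LP} it has a normal subgroup of bounded index which is perfect modulo an abelian normal subgroup $Z$. The group $Z$ is central, since $\mathbf G^\circ$ is connected and reductive. So a fixed power of any element is the product of an element of $Z$ and commutators.

For $t\in\F_\ell^\times$, the transfer from inertia at $\ell$ and (b) give $g\in G_E$ with $\omega(g)=t^{2[E:\Q]}$ and $\det A(g)=t^{-(n-1)[E:\Q]\dim A}$ for all blocks $A$. The corresponding element of $Z$ acts on the blocks by scalars which agree up to roots of unity of bounded order. A fixed power of it is scalar. This proves the first assertion. The elements on which $\omega$ is an $e$-th power are dense in $\mathbf G^\circ$, and so are the regular ones among them. Under $\rb^+$ they are scalar multiples of elements of $\rb^+(G_{E(\zeta_\ell)})$. This proves the second assertion.

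(d) We may assume $W$ irreducible. Consider a Frobenius element of $E$ above $p_0$. Its eigenvalues on the chief factors, viewed over $\F_\ell$, are reductions of fixed algebraic numbers of absolute value $1$. Its eigenvalues on $W(1)$ are reductions of fixed algebraic numbers of smaller absolute value. So $W(1)$ has no invariants and receives no non-zero equivariant homomorphism from the normal $\ell$-subgroup. The claim follows from inflation--restriction and Guralnick's theorem.
\end{proof}

\end{document}
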